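\documentclass[12pt,a4paper]{amsart}
\usepackage[in]{fullpage}
\usepackage{amssymb}
\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\G}{\mathbf G}\newcommand{\A}{\mathbf A}
\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\Ad}{Ad}

\title{Complexity of actions and the growth of invariant forms}
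\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group over a $p$-adic field $k$ with residue field of order $q$, and let $H$ be any algebraic subgroup. We prove that the $H(k)$-invariant linear forms on a representation of finite length, restricted to the vectors of level $n$, form a space of dimension $O(q^{nc})$, where $c$ is the $k$-complexity of $G/H$. The exponent is attained by a principal series, possibly after twisting by a character of $H(k)$. We also prove the corresponding statements over the reals.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero, let $G$ be a connected reductive $k$-group with minimal parabolic $k$-subgroup $P$, and let $H\subseteq G$ be any $k$-subgroup. The \emph{$k$-complexity} $c_k(X)$ of $X=G/H$ is the codimension of a generic $P$-orbit in $X$. For algebraically closed $k$ it is the exponent of growth of multiplicities in spaces of sections of line bundles on $X$; see Timashev \cite{Ti}. Over the reals, Kobayashi and Oshima \cite{KO} found the meaning of its vanishing (see also Kr\"otz--Schlichtkrull \cite{KS}).

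\begin{theorem}
Let $k=\RR$. Then $c_k(X)=0$ if and only if $\Hom_{H(k)}(\pi,\tau)$ is finite dimensional for all irreducible smooth admissible $\pi$ and all finite dimensional $\tau$.
\end{theorem}

Over $p$-adic fields, finiteness was proved by Delorme \cite{De} for symmetric spaces and by Sakellaridis--Venkatesh \cite[Thm.~5.1.5]{SV} for wavefront spherical varieties of split groups. Aizenbud--Gourevitch \cite{AG} proved it over $\RR$ for sufficiently small representations on non-spherical spaces. For most subgroups, however, the multiplicities are infinite. The purpose of this paper is to show that the $k$-complexity measures their size.

Let $k$ be a finite extension of $\QQ_p$ with ring of integers $\cO$, uniformizer $\varpi$ and residue field of order $q$. Embed $G$ into some $GL_N$ and put $K_n=G(k)\cap(1+\varpi^nM_N(\cO))$. Let $\pi$ be a smooth complex representation of $G(k)$. Let $\chi=\prod\chi_i\circ\nu_i$, where the $\nu_i$ are algebraic characters of $H$ and the $\chi_i$ are continuous characters of $k^\times$. The main case is $\chi=1$. We put
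\[
m_n(\pi,\chi):=\dim\{\ell|_{\pi^{K_n}}:\ \ell\in\Hom_{H(k)}(\pi,\chi)\}.
\]
Thus $m_n(\pi,1)$ is the dimension of the image of $\pi^{K_n}$ in the coinvariants $\pi_{H(k)}$.

\begin{theorem}\label{main}
Let $k$ be $p$-adic and $c=c_k(G/H)$.
\begin{enumerate}
\item[i)] If $\pi$ has finite length, then $m_n(\pi,\chi)=O(q^{nc})$. For irreducible $\pi$ and fixed $\chi$, the implied constant depends only on the Bernstein component of $\pi$.
\item[ii)] There are an unramified principal series $\pi$, an unramified $\chi$ and $\varepsilon>0$ with $m_n(\pi,\chi)\ge\varepsilon q^{nc}$ for all large $n$. One can take $\chi=1$ if $H$ is reductive or has no nontrivial $k$-characters.
\end{enumerate}
\end{theorem}

There is no assumption on $G$, $H$ or $p$. For $H=1$, part i) is the classical bound $\dim\pi^{K_n}=O(q^{n\dim G/P})$. For $c=0$ it is the finiteness of multiplicities. Our subject is the range in between, where we know of no earlier result of this kind. Here is an example. Three generic flags in $k^m$ are stabilized only by scalars, so $GL_m^3/GL_m$ has complexity $\binom{m-1}2$.

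\begin{corollary}
Let $\pi_1,\pi_2,\pi_3$ be representations of $GL_m(k)$ of finite length. The invariant trilinear forms, restricted to the vectors of level $n$, form a space of dimension $O(q^{n(m-1)(m-2)/2})$, and this exponent is optimal.
\end{corollary}

Theorem \ref{main} does not follow from counting orbits modulo $\varpi^n$, because it fails for compact open subgroups of $H(k)$. For instance, the Borel subgroup of $GL_2(\cO)$ has $n+1$ orbits on $\mathbf P^1(\cO/\varpi^n)$.

The geometric input is the following theorem of Knop and Zhgoon \cite[Thm.~4.2]{KZ}. Here $c(Y/P)=\operatorname{trdeg}k(Y)^P$, and \emph{$k$-dense} means that the $k$-points are Zariski dense.

\begin{theorem}\label{KZthm}
Let $X$ be an irreducible, $k$-dense, quasi-affine $G$-variety. Then $c(Y/P)\le c(X/P)$ for every irreducible, $k$-dense, $P$-stable subvariety $Y$.
\end{theorem}

This reduces the problem to cuspidal representations of Levi subgroups, provided that the level can be followed through the reduction. For this we introduce a notion of level which is stable under integration along algebraic maps. (For a different finiteness question on such integrals see \cite{AAC}.) In the cuspidal case, the local structure theorem of Knop--Kr\"otz \cite{KK} gives the desired bound up to a power of $n$, which comes from a split torus. To remove this power we show that, along long segments in the torus, the variety seen with precision $q^{-n}$ degenerates to a homogeneous space without cuspidal functions.

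The paper is organized as follows. Section \ref{s:tame} develops the notion of level. Section \ref{s:twist} proves a vanishing criterion for cuspidal functions. Sections \ref{s:cusp} and \ref{s:gen} prove the upper bound, and Section \ref{s:low} the lower bound. Section \ref{s:real} treats $k=\RR$.

\section{Tame families}\label{s:tame}

Until the end of Section \ref{s:gen}, the field $k$ is $p$-adic with valuation $v$. All algebraic objects are defined over $k$. Varieties are quasi-affine unless stated otherwise. We write $\cS(W)=C_c^\infty(W(k))$. The letter $C$ denotes constants which are independent of $n$ and may change from line to line.

``Definable'' means definable with parameters in the valued field $k$. Compact open subsets of $W(k)$ are definable. Definable subsets of $\ZZ^m$ are Presburger sets \cite{Cl}, which gives:

\begin{lemma}\label{linear}
A definable function $\NN\to\NN$ is bounded by an affine linear function.
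\end{lemma}

Typically we apply this to a bound which exists for each $n$ by compactness.

Fix a locally closed embedding of each variety $W$ into an affine space. It defines balls in $W(k)$. If $g_1,\dots,g_r$ cut out $\overline W\setminus W$ in $\overline W$, put
\[
h(w)=\max\bigl(0,\,-\min_iv(w_i),\,\min_jv(g_j(w))\bigr).
\]
The sets $\{h\le m\}$ are compact and open.

\begin{definition}
A \emph{family} on $W$ is a sequence $V=(V_n)_{n\ge1}$ of sets of complex functions on $W(k)$.
\begin{enumerate}
\item[i)] $V$ is \emph{moderate} if, for some $C$, every $\phi\in V_n$ is supported in $\{h\le Cn\}$ and constant on balls of radius $q^{-Cn}$.
\item[ii)] A \emph{gauge} on an irreducible variety consists of a dense open subset $W'$, a finite set $\Sigma\subset k[W']^\times$ and a constant $C\ge1$. It defines equivalence relations on $W'(k)$: we write $w\sim_nw'$ if
\[
v\bigl(\sigma(w')/\sigma(w)-1\bigr)\ge C+\max\bigl(0,\ n-|v(\sigma(w))|/C\bigr)\quad\text{for all }\sigma\in\Sigma.
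\]
\item[iii)] $V$ is \emph{tame} if every irreducible subvariety of $W$ has a gauge such that all $\phi\in V_n$ are constant on the classes of $\sim_n$. It is \emph{good} if it is moderate and tame.
\end{enumerate}
\end{definition}

By Lemma \ref{linear}, moderation does not depend on the embedding. Tameness is preserved by linear spans, products, quotients and pull-back along morphisms. There are two basic examples.

First, fix $m$ and finitely many regular functions $\sigma_i$. The set of all functions which depend only on the cosets $\sigma_i(w)(1+\varpi^m\cO)$, taken for every $n$, is tame. This covers any single element of $\cS(W)$, the indicator functions of all sets $\{h\le r\}$, and those of all cosets of a compact open subgroup of a split torus.

Second, let $\Omega\subseteq W(k)$ be compact and open. Let $\cS_n(\Omega)$ be the space of functions which are supported in $\Omega$ and constant on balls of radius $q^{-n}$. Then $(\cS_{n+C}(\Omega))_n$ is good: on each subvariety take for $\Sigma$ the nonzero coordinates.

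We need a local description of gauges. Let $\overline W$ be a smooth projective compactification of $W'$ with strict normal crossings boundary, on which all $\sigma\in\Sigma$ are morphisms to $\mathbf P^1$. A \emph{box} is an analytic chart $B=(\varpi^m\cO)^r\times(1+\varpi^m\cO)^{N-r}$ of $\overline W(k)$, with coordinates $y_j$, in which the boundary is $y_1\cdots y_r=0$. For $a\in\NN^N$ put
\begin{align*}
B_a&=\{y\in B:\ v(y_j)=a_j\text{ for all }j\},\\
T_{a,n}&=\{t\in(k^\times)^N:\ v(t_j-1)\ge C_1+\max(0,n-a_j/C_1)\text{ for all }j\}.
\end{align*}
If $C_1$ is large, then
\begin{equation}\label{box}
\text{every $T_{a,n}$-orbit in $B_a$ lies in one class of $\sim_n$.}
\end{equation}
Indeed, $\sigma=y^b\epsilon(y)$, where $\epsilon$ is an analytic unit and the $b_j$ have a common sign. The unit is controlled by $v(t_jy_j-y_j)\ge n+C_1$. The monomial is controlled because $b_j\ne0$ implies $a_j\le|v(\sigma(y))|+O(1)$.

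\begin{lemma}\label{count}
Let $W$ be smooth and irreducible of dimension $d$, with a gauge defined on all of $W$. Fix $C$ and $s\ge0$. Then $\{h\le Cn\}$ is covered by sets $E$, each contained in one class of $\sim_n$, with $\sum_E(1+\max_Eh)^s=O(q^{nd})$.
\end{lemma}

\begin{proof}
Choose $\overline W$ by resolution of singularities and cover $\overline W(k)$ by finitely many boxes with algebraic coordinates. On $B_a$ the numbers $1+h$ and $1+\sum a_j$ are comparable, by Lemma \ref{linear}. Take for $E$ the $T_{a,n}$-orbits. The sum for one box is bounded by a constant times a product of $d$ factors
\[
\sum_{0\le a\le Cn}(1+a)^sq^{\max(0,n-a/C_1)}=O(q^n).\qedhere
\]
\end{proof}

\begin{proposition}\label{integral}
Let $W$ be smooth, irreducible and $k$-dense, with a nonzero regular top form $\omega$. Let $V$ be a tame family on $Z\times W$ whose members are integrable in the second variable. Then the functions $z\mapsto\int_{W(k)}\phi(z,w)|\omega|$, $\phi\in V_n$, form a tame family on $Z$.
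\end{proposition}

\begin{proof}
We may assume that $Z$ is irreducible and $k$-dense, and we need only find a gauge on $Z$ itself. Fix a gauge for $V$ on $Z\times W$. By weak toroidalization \cite[Thm.~1.1]{ADK}, the projection has a birational model $p:\overline X\to\overline Z$ with the following properties. Both varieties are smooth and projective with strict normal crossings boundary. The map $p$ sends the interior to the interior, and $p^*$ is injective on logarithmic cotangent spaces. The interior of $\overline X$ is an open subset of the domain of the gauge on which $\omega$ does not vanish. All functions of the gauge are morphisms $\overline X\to\mathbf P^1$.

Let $x\in\overline X(k)$. Choose rational functions $z_1,\dots,z_d$, each a unit or an equation of a boundary component at $p(x)$, such that the $dz_i/z_i$ form a basis of the logarithmic cotangent space. They separate the points of a compact open neighborhood $\mathcal U$ of $p(x)$. After rescaling the $z_i$, there are arbitrarily small boxes $B$ around $x$ on which
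\[
z_i=\prod_jy_j^{A_{ij}},\qquad A\text{ an integer matrix of rank }d.
\]
To see this, write each $z_i$ as a unit times a monomial in the boundary equations. After a unimodular multiplicative change of the $z_i$, some exponent vectors are linearly independent and the others vanish. By the injectivity of $p^*$, the $z_i$ of the second kind can be used as further coordinates. The units in those of the first kind are absorbed into the boundary coordinates by extracting roots.

Take $B$ so small that $p(B)\subseteq\mathcal U$ and that, on each $B_a$, the fibre measure $|\omega|$ is a constant multiple of $|\bigwedge dy_j/y_j|\big/|\bigwedge dz_i/z_i|$. Cover $\overline X(k)$ by finitely many such boxes and refine this cover to a partition into compact open sets. For large $C_1$, the group $T_{a,n}$ preserves $B_a$, the fibre measures, the part of the partition assigned to $B$, and by \eqref{box} every $\phi\in V_n$. So it suffices to find, for each $B$, a gauge on $Z$ with this property: if $z\in p(B_a)$ and $z\sim_nz'$, then some $t\in T_{a,n}$ maps $B_a\cap p^{-1}(z)$ onto $B_a\cap p^{-1}(z')$.

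Let $A^j$ be the columns of $A$. For each basis $(A^j)_{j\in I}$ of $\QQ^d$ let $(\gamma_{I,j})$ be the dual basis, and let $D$ be a common denominator of all of these. The gauge consists of a large constant $C'$, the $z_i$, all monomials $z^{D\gamma_{I,j}}$, and the nonzero affine coordinates of a projective embedding of $\overline Z$. The last ones ensure that $z'\in\mathcal U$.

Given $a$, choose $I$ greedily in order of decreasing $a_j$. Then $\gamma_{I,j}(A^l)\ne0$ implies $a_l\le a_j$. Hence $|v(z^{D\gamma_{I,j}})|\le Ca_j$, with $C$ depending only on $A$. Put $u=(\log(z_i'/z_i))_i\in k^d$. Then $z\sim_nz'$ gives
\[
v(\gamma_{I,j}(u))\ge C'-v(D)+\max(0,n-Ca_j/C').
\]
Put $t_j=\exp\gamma_{I,j}(u)$ for $j\in I$ and $t_j=1$ otherwise. For large $C'$ we have $t\in T_{a,n}$, and $t$ multiplies the $i$-th coordinate of $p(y)$ by $z_i'/z_i$.
\end{proof}

\begin{lemma}\label{ops}
\begin{enumerate}
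\item[i)] Let a connected group $R$ act on $W$. The convolutions of a good family on $R$ with a good family on $W$ form a good family.
\item[ii)] Let $W_1\subseteq W$ be closed, smooth and irreducible. Every good family on $W_1$ extends to a good family on $W$. A good family on $W$ which vanishes on $W_1$ is good on $W\setminus W_1$.
\item[iii)] Let $p:W\to Z$ be Zariski locally trivial with fibre $\A^m$ or $\G_m$, and fix a relative volume form. Then fibre integration $p_*$ preserves good families, and every good family on $Z$ lifts to a good family on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each construction below, compactness and uniform continuity give, for each $n$, definable bounds for the supports and the radii of constancy. So moderation follows from Lemma \ref{linear}. This also proves the second assertion of ii). Tameness in i), and of $p_*V$ in iii), follows from Proposition \ref{integral}.

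For the extension in ii), let $V_n$ be supported in $\Omega_n=\{h\le Cn\}\subseteq W_1(k)$ and let $C'$ be large. Fix a nonzero regular top form on $W_1$. Let $\tilde\phi(w)$ be the mean of $\phi$ over the points of $\Omega_n$ within distance $q^{-C'n}$ of $w$, or zero if there are none. Then $\tilde\phi$ extends $\phi$, and it is a quotient of two integrals of tame families.

For the lift in iii), let $\alpha_n$ be the indicator function of $\{h\le C'n\}\subseteq W(k)$. For large $C'$, the function $p_*\alpha_n$ is positive on the support of every $\phi\in V_n$. Take $\alpha_n\cdot p^*(\phi/p_*\alpha_n)$.
\end{proof}

\section{Twisting by characters}\label{s:twist}

Let $A_G$ be the maximal split central torus of $G$. An idempotent $e$ of the Hecke algebra $\mathcal H$ of $G(k)$ is called \emph{cuspidal} if it kills every smooth representation induced from a Levi quotient of a proper parabolic subgroup. In this section and the next we fix such an $e$, and a compact open subgroup $J$ under which it is bi-invariant. We write $\ind_R^G$ for unnormalized compact induction from $R(k)$ to $G(k)$. This functor is exact and transitive.

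Extend the logarithm to a homomorphism $\log:k^\times\to k$ and let $\psi$ be any smooth character of $k$. Every $\nu\in X^*(R)\otimes\QQ$ then defines a smooth character $\psi_\nu=\psi\circ\log\nu$ of $R(k)$.

The proof of the next theorem combines Fourier expansion along unipotent subgroups, as in \cite{BZ}, \cite[\S9.5]{SV} and \cite{GGS}, with Kempf's idea of minimizing the norm of a cocharacter \cite{Ke}.

\begin{theorem}\label{twist}
Let $R\subseteq G$ be a connected subgroup containing $A_G$, let $\nu$ be a character of $R$ which is trivial on $A_G$, and let $\tau$ be a smooth representation of $R(k)$. If $e$ kills $\ind_R^G\tau$, then it kills $\ind_R^G(\tau\otimes\psi_\nu)$.
\end{theorem}

\begin{proof}
A rational cocharacter $\mu$ of the derived group defines a grading $\g=\bigoplus\g_i$ and a parabolic subgroup $Q(\mu)=MU$ with Lie algebra $\g_{\ge0}$. Let $\mu^*\in X^*(Q(\mu))\otimes\QQ$ be the dual of $\mu$ under the Killing form, and let $\|\mu\|$ be its norm. Call $(R,\tau,\mu)$ \emph{bad} if $R$ is any subgroup of $Q(\mu)$ and $e$ kills $\ind_R^G\tau$ but not $\ind_R^G(\tau\otimes\psi_{\mu^*})$.

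It suffices to show that there are no bad triples. Indeed, let $R$ be as in the theorem and let $Q$ be minimal among the parabolic subgroups containing it. The image of $R$ in the Levi quotient $M$ lies in no proper parabolic subgroup. So it is reductive \cite{BT}, and its split central torus lies in $A_M$. Hence $\nu$ extends to an element of $X^*(Q)\otimes\QQ$. This element equals $\mu_1^*-\mu_2^*$ for some $\mu_i$ with $Q(\mu_i)=Q$. Now twist twice, using $\psi$ and $\psi^{-1}$.

\emph{Step 1. From a bad triple $(R,\tau,\mu)$ we construct a bad triple $(R',\tau',\mu')$ with $R'\subseteq RU$, with $\mu'^*=\mu^*$ on $R'$, and with $\|\mu'\|<\|\mu\|$.}

Clearly $\mu\ne0$. Inducing to $RU$, we may assume $U\subseteq R$. Filter $\tau$ by the kernels of the maps to its coinvariants under the groups $U_{\ge i}$. By exactness, one subquotient is again bad. It is not $\tau_U$, because $e$ is cuspidal. So we may assume, for some $i>0$, that $U_{>i}$ acts trivially and that $U_{\ge i}/U_{>i}=\g_i$ has no coinvariants. By Fourier transformation, $\tau$ is then the space of compactly supported sections of an $R(k)$-equivariant sheaf $\mathcal F$ on $\g_{-i}(k)\setminus\{0\}$.

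By Frobenius reciprocity, $e\ind_R^G\tau$ is the space of $R(k)$-coinvariants of $\tau\otimes e\mathcal H$, twisted by a modulus character. The localization theorem \cite[6.9, 6.15]{BZ} says that, for an algebraic action, the sections of an equivariant sheaf have no coinvariants if this holds on each orbit. Hence there is an orbit $R(k)x$ whose space of sections is again bad. That space is $\ind_{R_x}^R\mathcal F_x$. So $(R',\tau',\mu)$ is bad, where $R'=R_x\subseteq M_xU$ and $\tau'=\mathcal F_x$.

Complete $x$ to an $\mathfrak{sl}_2$-triple $(x,\eta,x')$ with $\eta\in\g_0$ and $x'\in\g_i$, and view $\eta$ as a cocharacter. Put $\mu'=\mu+s\eta$ for a small rational $s>0$. Then $Q(\mu')=(M\cap Q(\eta))U$ contains $M_xU$. Since $\eta=[x,x']$ is orthogonal to the Lie algebra of $M_xU$, we have $\mu'^*=\mu^*$ on $R'$. Finally $(\mu,\eta)=-\frac i2(\eta,\eta)<0$, so $\|\mu'\|<\|\mu\|$.

\emph{Step 2.} Choose a bad triple for which the $k$-rank of $R$ is minimal. Let $T$ be a maximal split torus of $R$ and put $\nu_0=\mu^*|_T$. Let $\mathcal C$ be the class of all bad triples for which $T$ is a maximal split torus of $R$ and $\mu^*|_T=\nu_0$. Step 1 cannot lower the rank. So, after conjugation in $(RU)(k)$, it maps $\mathcal C$ to itself. We obtain a contradiction by showing that $\|\mu\|$ attains a minimum on $\mathcal C$.

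Fix a maximal split torus $A\supseteq T$ of $G$ and take a triple in $\mathcal C$. After conjugating $\mu$ by $U(k)$, and then the triple by $Z_G(T)(k)$, we may assume that $\mu$ takes values in $A$. The cocharacters $\mu_0$ of $A$ in the derived group with $Q(\mu_0)\supseteq Q(\mu)$ and $\mu_0^*|_T=\nu_0$ form one of finitely many closed rational polyhedra. Let $\mu_0$ be its point of least norm, which is rational. An element of $X^*(R)\otimes\QQ$ is determined by its restriction to $T$. Thus $(R,\tau,\mu_0)\in\mathcal C$, and $\|\mu_0\|\le\|\mu\|$ belongs to a fixed finite set.
\end{proof}

\begin{corollary}\label{vanish}
Let $S_0\subseteq G$ be a connected subgroup which is normalized by a cocharacter $\lambda$, and put $R=S_0\lambda(\G_m)A_G$. Assume:
\begin{enumerate}
\item[i)] some character $\nu$ of $R$ is trivial on $S_0A_G$ but not on $\lambda(\G_m)$;
\item[ii)] for some open subgroup $\Gamma\subseteq\cO^\times$ we have $g\lambda(\Gamma)\subseteq JgS_0(k)$ for all $g\in G(k)$.
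\end{enumerate}
Then $e$ kills $C_c^\infty(G(k)/S_0(k))$.
\end{corollary}

\begin{proof}
The group $R/S_0$ is commutative. So $\ind_{S_0}^R1$ is a direct sum of representations $\tau$ on which $S_0(k)$ acts trivially and $\lambda(\Gamma)$ acts by a character. If this character is nontrivial, then $\ind_R^G\tau$ has no $J$-fixed vectors by ii), so $e$ kills it. If it is trivial, choose $\psi$ such that $\psi_\nu$ is nontrivial on $\lambda(\Gamma)$, and apply Theorem \ref{twist} to $\tau\otimes\psi_\nu^{-1}$.
\end{proof}

\section{The cuspidal case}\label{s:cusp}

This section is devoted to the proof of the following statement.

\begin{proposition}\label{cusp}
Let $Z$ be an irreducible $k$-dense $G$-variety and $c=c(Z/P)$. Then $Z$ has a dense open $G$-stable subset $Z'$ with the following property. For every good family $V$ on $Z'$ there is a good family $V'$ on $Z'$ with $|V'_n|=O(q^{nc})$ and
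\begin{equation}\label{span}
eV_n\subseteq\operatorname{span}\{ae\phi':\ \phi'\in V'_n,\ a\in A_G(k),\ h(a)\le Cn\}.
\end{equation}
\end{proposition}

\subsection*{Local structure}
Write $P=LN$, where $N$ is the unipotent radical and $L$ is the centralizer of a maximal split torus $A$. We use the local structure theorem in the following form (\cite[\S\S3--4]{KK}, see also \cite[\S6]{KZ}). It holds over every field of characteristic zero.

There is a $P$-semiinvariant $f\in k[Z]$ such that $Z_f=\{f\ne0\}$ is affine, lies in any prescribed dense $P$-stable open set, and has the following structure. Let $Q_f=L_fU$ be the stabilizer of the line $kf$, with unipotent radical $U$ and Levi subgroup $L_f\supseteq L$. For $z\in Z_f$ let $\delta(z)\in\g^*$ be the differential at $1$ of $g\mapsto f(gz)/f(z)$. Then $\delta$ maps $Z_f$ equivariantly onto a closed orbit $Q_f\xi=U\xi\cong U$, where $\xi$ is fixed by $L_f$. With $Z_0=\delta^{-1}(\xi)$, the map $U\times Z_0\to Z_f$ is an isomorphism, and $N\cap L_f$ acts trivially on $Z_0$.

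We may assume that all $P$-orbits in $Z_f$ have codimension $c$, and that there is a smooth $P$-invariant morphism $b=(b_1,\dots,b_c):Z_f\to\A^c$. Replacing $f$ by a power, we have $fb_l\in k[Z]$.

Choose a finite set $\Theta\subset k[Z]^N$ of nonzero $A$-eigenfunctions which contains $f$ and, together with $1/f$, generates $k[Z_f]^N=k[Z_0]$. Write $\theta(az)=\chi_\theta(a)\theta(z)$. Choose $\Theta_0\subseteq\Theta$ such that the $\chi_\theta|_{A_G}$ with $\theta\in\Theta_0$ form a basis of the $\QQ$-span of all $\chi_\theta|_{A_G}$. The group $A_0=\bigcap\ker\chi_\theta$ acts trivially on $Z_0$. Let $T\subseteq A$ be a subtorus with $A=TA_0$ and $T\cap A_0$ finite.

Let $Z'$ be the set of smooth points $z$ such that no $\theta\in\Theta$ vanishes identically on $Gz$. For $z\in Z'(k)$ put $\kappa_\theta(z)=\min_{g\in J}v(\theta(gz))$. This is the minimum of the valuations of finitely many regular functions. Choose a subgroup $\Lambda\subseteq A_G(k)$ which $(v\circ\chi_\theta)_{\theta\in\Theta_0}$ maps isomorphically onto a subgroup of finite index in $\ZZ^{\Theta_0}$. Let $D$ be the preimage under $(\kappa_\theta)_{\theta\in\Theta_0}$ of a set of coset representatives. Then $D$ is open, closed and $J$-stable, the function $1_D$ is tame, and $Z'(k)=\bigsqcup_{a\in\Lambda}aD$.

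For $\phi\in V_n$ we have $e\phi=\sum_aa^{-1}e(1_D\cdot ae\phi)$, where only $a\in\Lambda$ with $h(a)\le Cn$ contribute. The functions $ae\phi$ for these $a$ span a good family, by Lemma \ref{ops}\,i). So we may assume that each $V_n$ is a vector space of functions fixed by $e$, and it suffices to prove
\begin{equation}\label{goal}
\dim 1_DV_n=O(q^{nc}).
\end{equation}
A basis of $1_DV_n$ then serves as $V'_n$.

\subsection*{Reduction to slices}
The functions $g\mapsto\theta(gz)$ lie in a fixed finite dimensional subspace of the domain $k[G]$. By compactness, the supremum on $J$ of their product is at least a constant times the product of their suprema. Hence there is $C_0$ such that every $J$-orbit in $Z'(k)$ contains a point $z$ with $v(\theta(z))\le\kappa_\theta(z)+C_0$ for all $\theta\in\Theta$. We call such points \emph{general}. They form an open set on which $\delta$ is bounded.

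The quotient $L(k)/T(k)A_0(k)$ is compact. So there is a compact open set $\Omega\subset(UL)(k)$ such that, for all $y\in Z_0(k)$, the general points of $U(k)L(k)y$ lie in $\Omega T(k)y$. Cover $\Omega$ by finitely many cosets $Jg_0$. For each $g_0$ there are a finite set $\cG\ni g_0$ and numbers $e_g$ such that
\begin{equation}\label{eg}
(e\phi)(g_0z)=\sum_{g\in\cG}e_g\,\phi(gz)
\end{equation}
for every $J$-invariant function $\phi$ on any $G(k)$-space. Let $T_1$ be the intersection of $T(k)$ with the groups $g^{-1}Jg$, for all these $g$.

The number of $L(k)$-orbits in a fibre of $b:Z_0(k)\to k^c$ is bounded. Otherwise some fibre would contain infinitely many orbits over an ultrapower of $k$. But that field has finitely many extensions of each degree, so a homogeneous space over it has finitely many rational orbits \cite[III.4.4]{Se}. Applying definable choice a bounded number of times, we get a definable subset of $Z_0(k)$ which meets every $L(k)$-orbit and has finite fibres over $k^c$. Its Zariski closure has dimension at most $c$ (see \cite{SD} for both facts).

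Let $Y$ run through the components of this closure which dominate $\A^c$. The union of the sets $U(k)L(k)Y(k)$ contains a dense subset of $Z'(k)$. This remains true if each $Y$ is replaced by a dense open subset, since only points over a proper closed subset of $\A^c$ are lost. So we may assume that $Y\subseteq Z'$ and that $b|_Y$ is \'etale. Then $L\times Y\to Z_0$ is a submersion. We shrink $Y$ twice more.

First, consider the functions $y\mapsto\phi(gty)$ with $\phi\in V_n$, $t\in T(k)$, and $g$ in one of the sets $\cG$. Each is the mean of $\phi(g't'y)$ over $(g',t')\in Jg\times tT_1$. By Proposition \ref{integral} they form a tame family. We fix a gauge for it which contains the $b_l$, and assume that it is defined on all of $Y$.

Second, for $t\in T(k)$ and $y\in Y(k)$ define regular functions on $G$ by
\[
\theta_{t,y}(g)=\theta(t^{-1}gty)=\chi_\theta(t)^{-1}\theta(gty),\qquad
\rho^l_{t,y}(g)=f_{t,y}(g)\bigl(b_l(gty)-b_l(y)\bigr).
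\]
They arise from $\theta_{1,y}$ and $\rho^l_{1,y}$ through conjugation by $t$. They lie in a finite dimensional subspace of $k[G]$ which is stable under left and right translations. Fix a basis of it consisting of eigenvectors for conjugation by $T$. Every coordinate of these functions then has the form
\begin{equation}\label{mono}
\gamma(t)\,\sigma(y),\qquad\gamma\in X^*(T),\ \sigma\in k[Y].
\end{equation}
We assume that each $\sigma$ is zero or invertible. Since $\theta$ does not vanish identically on $LY$, each $\theta_{t,y}$ has a nonzero coordinate with $\gamma=0$. Let $r(t,y)\le\infty$ be the least valuation of a coordinate of one of the $\rho^l_{t,y}$, and put
\[
j=j(t,y,n)=\max(0,\,n-r(t,y)).
\]

Call $(t,y)$ \emph{admissible} if $\Omega ty$ contains a general point of $D$. This is a definable condition. For $\omega\in\Omega$ we have $\theta(\omega ty)=\chi_\theta(t)\theta(\omega y)$. So, if $(t,y)$ is admissible and $y$ stays in a compact set, then
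\begin{equation}\label{bounded}
\theta_{t,y}\text{ is bounded for }\theta\in\Theta,\qquad v(\chi_\theta(t))\text{ is bounded for }\theta\in\Theta_0.
\end{equation}
For the second assertion we used that $\theta_{t,y}$ is also bounded away from $0$.

Let $\cA_n$ be the set of admissible pairs with $h(t),h(y)\le Cn$. Every ball in $D$ has a $J$-translate which contains a general point of the form $\omega ty$. By Lemma \ref{linear}, for large $C$ the function $1_D\phi$ with $\phi\in V_n$ is therefore determined by the values $\phi(g_0ty)$ with $(t,y)\in\cA_n$, for the various $g_0$ and $Y$. From now on we fix $g_0$ and $Y$. We have to show that the linear forms
\[
\ell_{t,y}:V_n\to\mathbb C,\quad\phi\mapsto\phi(g_0ty),\qquad(t,y)\in\cA_n,
\]
span a space of dimension $O(q^{nc})$. Note that $\ell_{t,y}$ depends only on $tT_1$ and on the class of $y$ for $\sim_n$.

\subsection*{Limits}

\begin{lemma}\label{limit}
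Let $(t_i,y_i)$ be admissible pairs with $y_i\to y\in Y(k)$ and $\theta_{t_i,y_i}\to\theta_\infty$ for all $\theta\in\Theta$. Let $S$ be the identity component of the common stabilizer of the $\theta_\infty$ under right translation. For $g$ in a neighborhood of $S(k)$ and large $i$ we can write
\[
gt_iy_i=p_i(g)\,t_i\,y_i(g),\qquad p_i(g)\in(UL)(k),\quad y_i(g)\in Y(k).
\]
Here $p_i(g)$ and $y_i(g)$ converge locally uniformly to continuous functions $p(g)$ and $y(g)$, which equal $1$ and $y$ on $S(k)$.
\end{lemma}

\begin{proof}
We have $f_\infty(1)=f(y)\ne0$. If $f_\infty(g)\ne0$, then $gt_iy_i=u_it_ix_i$ for large $i$, with $u_i\in U(k)$ and $x_i\in Z_0(k)$. Here $u_i\xi$ is the differential at $1$ of $g'\mapsto f_{t_i,y_i}(g'g)/f_{t_i,y_i}(g)$, and $\theta(x_i)=\theta_{t_i,y_i}(g)$. So $u_i$ and $x_i$ converge locally uniformly in $g$. The limits are continuous and right $S(k)$-invariant, and they equal $1$ and $y$ at $g=1$. Now apply to $x_i$ a local section of $L\times Y\to Z_0$ through $(1,y)$, and use that $L$ commutes with $t_i$.
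\end{proof}

The next lemma shows that many of the forms $\ell_{t,y}$ coincide when $j$ is large.

\begin{lemma}\label{gain}
Let $(t,y)$ be admissible with $r(t,y)<\infty$. Then for some $l$ the set
\[
\{b_l(y'):\ y'\in Y(k),\ h(y')=h(y),\ g_0ty'\in Jg_0ty\}
\]
contains a ball of radius $q^{-r(t,y)-C(1+h(y))}$.
\end{lemma}

\begin{proof}
By Lemma \ref{linear} it suffices to show that, for bounded $h(y)$, there is a ball of radius $q^{-r(t,y)-O(1)}$. Suppose that a sequence $(t_i,y_i)$ violates this, and put $r_i=r(t_i,y_i)$. By \eqref{bounded} we may assume that Lemma \ref{limit} applies and that $\varpi^{-r_i}\rho^l_{t_i,y_i}\to\rho\ne0$ for some $l$. Then
\[
\varpi^{-r_i}\bigl(b_l(y_i(g))-b_l(y_i)\bigr)=\varpi^{-r_i}\rho^l_{t_i,y_i}(g)/f_{t_i,y_i}(g)\longrightarrow\rho(g)/f_\infty(g).
\]
The limit is not constant, since $\rho(1)=0$. So it is a submersion at some point of any compact open neighborhood $O$ of $1$. By the implicit function theorem, the images of $O$ under the left hand side contain a fixed ball for all large $i$. If $O$ is small and $i$ is large, then $p_i(g)^{-1}g\in g_0^{-1}Jg_0$ and $h(y_i(g))=h(y_i)$ for $g\in O$. This is a contradiction.
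\end{proof}

We now use cuspidality. Given $(t,y,n)$, join $g,g'\in\cG$ by an edge if $g'ty\in Jgty'$ for some $y'\sim_ny$. In that case $\phi(g'ty)=\phi(gty)$ for $\phi\in V_n$. Call $(t,y,n)$ \emph{null} if the sum of the $e_g$ over every connected component of this graph is zero. This condition is definable, and by \eqref{eg} it implies $\ell_{t,y}=0$. Let $v(t)\in X_*(T)$ be the valuation of $t$.

\begin{lemma}\label{apex}
There is a finite set $\Pi\subset X_*(T)\otimes\QQ$ with the following property. If $(t,y)\in\cA_n$ and $(t,y,n)$ is not null, then $\operatorname{dist}(v(t),n\Pi)\le C(1+h(y)+j)$.
\end{lemma}

\begin{proof}
Consider the finitely many characters $\gamma$ in \eqref{mono}, together with the $\chi_\theta|_T$. Let $\Pi$ consist of $0$ and of all points at which some basis chosen from these characters takes values in $\{0,1\}$. By Lemma \ref{linear} it suffices to bound the distance, uniformly in $n$, when $h(y)+j$ is bounded.

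Suppose that $(t_i,y_i,n_i)$ is a sequence of such triples along which the distance tends to infinity. Then $n_i\to\infty$, because $h(t_i)\le Cn_i$. We may assume that Lemma \ref{limit} applies and, since $j$ is bounded, that $\varpi^{-n_i}\rho^l_{t_i,y_i}\to\rho^l_\infty$ for all $l$. By \eqref{mono},
\begin{equation}\label{same}
\text{$\theta_\infty$ and $\rho^l_\infty$ do not change if $(y_i)$ is replaced by any sequence tending to $y$.}
\end{equation}
Put $\beta=(\rho^l_\infty/f_\infty)_l$, so that $\beta(g)=\lim\varpi^{-n_i}(b(gt_iy_i)-b(y_i))$ wherever $f_\infty(g)\ne0$.

\emph{Step 1: the group $S_0$.} For $g$ near $1$ we have $b(y(g))=b(y)$, since $n_i\to\infty$. As $b|_Y$ is \'etale, $y(g)=y$. Now $\theta_{t_i,y_i}(g'g)=\theta_{t_i,y_i(g)}(g'p_i(g))$, so \eqref{same} gives $\theta_\infty(g'g)=\theta_\infty(g'p(g))$ for all $g'$. Hence $g\in p(g)S(k)$. It follows that $ULS$ contains a dense open subset of $G$.

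For $s,s'\in S(k)$ we have
\[
b(s'st_iy_i)-b(y_i)=\bigl[b(s'p_i(s)t_iy_i(s))-b(y_i(s))\bigr]+\bigl[b(y_i(s))-b(y_i)\bigr].
\]
Multiplying by $\varpi^{-n_i}$ and using \eqref{same}, we get $\beta(s's)=\beta(s')+\beta(s)$. So $\beta$ restricts to a homomorphism $S\to\G_a^c$. Let $S_0$ be its kernel. It is connected, because the characteristic is zero.

\emph{Step 2: the cocharacter $\lambda$.} Consider the characters $\gamma$ which belong to the nonzero coordinates of the $\theta_\infty$ and $\rho^l_\infty$, together with the $\chi_\theta$ for $\theta\in\Theta_0$. The value of each of them on $v(t_i)$ is $O(1)$ or $n_i+O(1)$. If they spanned $X^*(T)\otimes\QQ$, then $v(t_i)$ would stay at bounded distance from $n_i\Pi$. So some $0\ne\lambda\in X_*(T)$ is orthogonal to all of them.

The functions $\theta_\infty$ and $\beta$ are then invariant under conjugation by $\lambda$. Since $\theta_\infty$ is an eigenfunction for left translation by $A$, the group $\lambda(\G_m)A_G$ acts on it by $\chi_\theta$ under right translation as well. Hence $\lambda$ normalizes $S$ and $S_0$, and it acts trivially on $S/S_0$.

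\emph{Step 3: the hypotheses of Corollary \ref{vanish}.} The group $R=S_0\lambda(\G_m)A_G$ acts on $\theta_\infty$ by a character $\nu_\theta$ which is trivial on $S_0$. Some $\nu_\theta$ is nontrivial on $\lambda$, because $T\cap A_0$ is finite. The $\nu_{\theta'}$ with $\theta'\in\Theta_0$ are trivial on $\lambda$. Subtracting a combination of them from a multiple of $\nu_\theta$, we get a character which is trivial on $A_G$. This proves i).

Let $g\in G(k)$. To check ii), we may move $g$ inside $Jg$. So we assume that $|f_\infty|$ attains its maximum on $Jg$ at $g$, and that $g=uls$ with geometric points $u\in U$, $l\in L$, $s\in S$. The differential at $1$ of $g'\mapsto f_\infty(g'g)/f_\infty(g)$ is rational, is bounded independently of $g$, and equals $u\xi$. So $u$ lies in a fixed compact subset of $U(k)$. For $\zeta\in k^\times$ we have
\[
u\lambda(\zeta)u^{-1}g=g\lambda(\zeta)\cdot\lambda(\zeta)^{-1}s^{-1}\lambda(\zeta)s\in g\lambda(\zeta)S_0(k).
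\]
If $\zeta$ lies in a small fixed neighborhood of $1$, then $u\lambda(\zeta)u^{-1}\in J$. This proves ii).

\emph{Step 4.} By Corollary \ref{vanish}, $e$ kills the indicator function of every double coset $JgS_0(k)$. By \eqref{eg}, the sum of the $e_g$ over the part of $\cG$ in any such double coset is zero.

Let $g,g'\in\cG$ with $g'\in Jgs$ and $s\in S_0(k)$. Since $p_i(s)\to1$, we have $g't_iy_i\in Jgt_iy_i(s)$ for large $i$. Since $\beta(s)=0$ and $b|_Y$ is \'etale, the distance from $y_i(s)$ to $y_i$ is $o(q^{-n_i})$. So $y_i(s)\sim_{n_i}y_i$ for large $i$, and $g,g'$ are joined by an edge. Hence $(t_i,y_i,n_i)$ is null for large $i$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
Choose $\mathcal B\subseteq\cA_n$ such that the corresponding forms $\ell_{t,y}$ are a basis of the span of all of them. None of these pairs is null. Put $d=\dim T$ and fix a large constant $C_2$.

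Consider first the pairs in $\mathcal B$ with $j\le C_2(1+h(y))$. Cover $\{h\le Cn\}\subseteq Y(k)$ by sets $E$ as in Lemma \ref{count}. By Lemma \ref{apex}, the pairs with $y\in E$ involve $O((1+\max_Eh)^d)$ cosets $tT_1$, and each coset occurs at most once. So there are $O(q^{nc})$ such pairs in total.

Next fix $j\ge1$ and consider the pairs with this value of $j$ and with $1+h(y)<j/C_2$. By Lemma \ref{apex} they involve $O(j^d)$ cosets $tT_1$. The $b_l$ belong to the gauge, so $b_l$ maps the class of a point $y'$ into a ball of radius $q^{-n+C(1+h(y'))}$. By Lemma \ref{gain}, the points $y'$ with $h(y')=h(y)$ and $\ell_{t,y'}=\ell_{t,y}$ therefore meet at least $q^{j-C(1+h(y))}$ classes. This is at least $q^{j/2}$ if $C_2$ is large. Different pairs in $\mathcal B$ with the same coset $tT_1$ give disjoint sets of classes. Only $O(q^{nc})$ classes are available, by Lemma \ref{count}. So there are $O(j^dq^{nc-j/2})$ such pairs. Summing over $j$ gives $|\mathcal B|=O(q^{nc})$, which proves \eqref{goal}.
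\end{proof}

\section{The general case}\label{s:gen}

From now on $Q=MU$ denotes a parabolic subgroup containing $P$, with Levi subgroup $M\supseteq A$, and $e$ is a cuspidal idempotent of $M$. We write $\cS(W)_U$ for the $U(k)$-coinvariants.

\begin{proposition}\label{jacquet}
Let $W$ be a $Q$-variety such that $c(W'/P)\le c$ for all irreducible, $k$-dense, $Q$-stable subvarieties $W'$. Let $V$ be a good family on $W$. Then the image of $eV_n$ in $e\cS(W)_U$ lies in an $A_M(k)$-submodule with $O(q^{nc})$ generators.
\end{proposition}

\begin{proof}
Let $W_1$ be an irreducible, $k$-dense, $Q$-stable subvariety. After shrinking, it has a geometric quotient $Z=W_1/U$ which is a smooth quasi-affine $M$-variety (see \cite[\S3]{KK}). The generic fibre is a homogeneous space of a unipotent group, hence an affine space. Translating by $M(k)$ and shrinking again, we may assume that $W_1\to Z$ is Zariski locally trivial. The group $U(k)$ is transitive on the $k$-points of each fibre.

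Let $\tilde Z\to Z$ be the $\G_m$-torsor of $U$-invariant volume forms on the fibres, and put $\tilde W=W_1\times_Z\tilde Z$. Integration along fibres gives $M(k)$-equivariant maps
\[
\cS(\tilde Z)\xleftarrow{\ \sim\ }\cS(\tilde W)_U\longrightarrow\cS(W_1)_U.
\]
The first is $k^\times$-equivariant up to an unramified character, and the second is $k^\times$-invariant. The complexity of $\tilde Z$ under $M\times\G_m$ is $c(W_1/P)\le c$. Apply Proposition \ref{cusp} to $\tilde Z$ and to the product of $e$ with the idempotent of $\cO^\times$. Good families can be moved in both directions along the two maps, by Lemma \ref{ops}\,iii). So, after shrinking $W_1$ once more, every good family on $W_1$ satisfies \eqref{span} in $\cS(W_1)_U$, with $A_M$ in place of $A_G$.

By Noetherian induction, $W$ has a finite $Q$-stable stratification in which each stratum is of this kind or has no $k$-points. We argue by induction on the number of strata. Let $W_1$ be a closed stratum; we may assume that it has $k$-points. Apply the above to $V|_{W_1}$, and extend the resulting family $V'$ to $W$ by Lemma \ref{ops}\,ii).

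For $\phi\in V_n$ we can now subtract from $e\phi$ a linear combination of functions $ae\phi'$, with $\phi'\in V'_n$ and $h(a)\le Cn$, such that the difference $\phi_1$ has integral zero over every $U(k)$-orbit in $W_1(k)$. The functions $\phi_1$ form a good family, by Lemma \ref{ops}\,i).

Embed $U$ into a group of upper unitriangular matrices, and let $U_m$ be the compact open subgroup defined by $v(u_{ij})\ge-m(j-i)$. By compactness and Lemma \ref{linear}, there is $C$ such that the support of $\phi_1$ meets each $U(k)$-orbit of $W_1(k)$ inside a single $U_{Cn}$-orbit. So the average $\phi_2$ of $\phi_1$ over $U_{Cn}$ vanishes on $W_1$. By Lemma \ref{ops}, the functions $\phi_2$ form a good family on $W\setminus W_1$. In $\cS(W)_U$ we have $\phi_1=e\phi_1=e\phi_2$. The generators given by the induction hypothesis, together with $eV'_n$, are as required.
\end{proof}

\begin{theorem}\label{variety}
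Let $X$ be an irreducible, $k$-dense, quasi-affine $G$-variety, let $c=c(X/P)$, and let $\Omega\subseteq X(k)$ be compact and open. Let $\pi$ be a smooth representation of finite length. Then the image of $\cS_n(\Omega)\otimes\pi$ in $(\cS(X)\otimes\pi)_{G(k)}$ has dimension $O(q^{nc})$. For irreducible $\pi$ the constant depends only on the Bernstein component.
\end{theorem}

\begin{proof}
We use standard facts from \cite{Be}. The representation $\pi$ is a quotient of a finite sum of representations $\ind_Q^G\sigma$ with $\sigma$ cuspidal of finite length. If $\pi$ is irreducible, one irreducible $\sigma$ suffices. So let $\pi=\ind_Q^G\sigma$. Then
\[
(\cS(X)\otimes\pi)_{G(k)}=(\cS(X)_U\otimes\sigma')_{M(k)},
\]
where $\sigma'$ is an unramified twist of $\sigma$. Since $Q(k)\backslash G(k)$ is compact, the image in question lies in that of $\cS_{n+C}(\Omega_1)\otimes\sigma'$ for some $\Omega_1$.

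Choose a cuspidal idempotent $e$ of $M$ such that $\check e\sigma'$ generates $\sigma'$, where $\check e(m)=e(m^{-1})$. One can take for $\check e$ the projector onto the $J$-fixed vectors in the Bernstein components of $\sigma'$, for a small compact open $J\subset M(k)$. In the coinvariants we have $\phi\otimes m\check ew=em^{-1}\phi\otimes\check ew$. So it suffices to show that the classes of the functions
\[
em\phi,\qquad m\in M(k),\ \phi\in\cS_{n+C}(\Omega_1),
\]
lie in an $A_M(k)$-submodule of $e\cS(X)_U$ with $O(q^{nc})$ generators. The dimension of the image is then at most $\dim\check e\sigma'$ times the number of generators. Both factors are unchanged by unramified twists of $\sigma$.

By the Cartan decomposition, $em\phi=eg_0a\phi'$, where $g_0$ lies in a fixed finite set, $a\in A(k)$, and $\phi'\in\cS_{n+C}(\Omega_2)$ for a fixed $\Omega_2$. The function $\phi'$ is invariant under $K_{n+C}$. As $e$ is cuspidal, the unipotent radical of each proper parabolic subgroup of $M$ has a compact open subgroup $U'$ such that $eg_0$ kills all $U'$-fixed vectors. If $|v(\alpha(a))|>Cn$ for a root $\alpha$ of $M$, with $C$ large, then $aK_{n+C}a^{-1}$ contains such a group $U'$ for a maximal parabolic subgroup containing $A$. In that case $eg_0a\phi'=0$.

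Modulo $A_M(k)$, we may therefore assume $h(a)\le Cn$. The function $eg_0a\phi'$ does not change if $a$ is averaged over its coset modulo $A(k)\cap g_0^{-1}Jg_0$. So these functions form a good family, by Lemma \ref{ops}\,i). By Theorem \ref{KZthm}, we can apply Proposition \ref{jacquet} to it with $W=X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}\,i)]
Let $\nu_1,\dots,\nu_r$ generate the group of $k$-characters of $H$, and write $\chi=\prod\chi_i\circ\nu_i$. Replace $G$ by $G\times\G_m^r$, replace $H$ by the graph of $(\nu_i)$, and replace $\pi$ by $\pi\boxtimes(\chi_i^{-1})_i$. This does not change the complexity. So we may assume that $\chi=1$ and that every character of $H$ extends to $G$. Then $X=G/H$ is quasi-affine by Chevalley's theorem, and it has a $G$-semiinvariant volume form $\omega$.

An $H(k)$-invariant form $\ell$ on $\pi$ defines the bilinear form
\[
(\phi,w)\mapsto\int_{G(k)/H(k)}\phi(gH)\,\ell(g^{-1}w)\,|\omega|.
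\]
It is $G(k)$-invariant on $\cS(X)\otimes\pi'$, for a fixed unramified twist $\pi'$ of $\pi$. Let $\phi$ be the indicator function of $K_nH(k)/H(k)$. It lies in $\cS_{n+C}(\Omega)$ for a fixed $\Omega$, because $G\to X$ is a submersion. For $w\in\pi^{K_n}$ the integral is $\ell(w)$ times the volume of the support of $\phi$. So the assertion follows from Theorem \ref{variety}.
\end{proof}

\section{The lower bound}\label{s:low}

In this section $k$ is $p$-adic or real. We construct invariant forms in the usual way, by integrating powers of a semiinvariant (compare \cite{KO}).

After the extension of $G$ by a torus used above, we may assume that $X=G/H$ is quasi-affine. No extension is needed if $H$ is reductive or has no $k$-characters, and in these cases $H(k)$ is unimodular. Let $f$, $U$ and $b$ be as in Section \ref{s:cusp}, for $Z=X$. We also view $f$ and $b$ as functions on $G$.

Let $g\in G(k)$ with $f(g)\ne0$, and put $x=gH$. The orbit $Px\cong U\times L/L'$ is closed in $X_f$. The group $L'$ is reductive, because $L(k)$ has no nontrivial unipotent elements. So a regular pluricanonical form on $Px$ defines a measure $\mu_g$ on $P(k)x$ which is semiinvariant under $P(k)$, with a character independent of $g$. The function $f$ vanishes on the boundary of $Px$ in $X$. Resolving the singularities of the closure, we see that $|f|^s\mu_g$ is a Radon measure on $X(k)$ for all large $s\in\NN$.

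Fix a compact set $O\subset\{f\ne0\}\subseteq G(k)$ with nonempty interior. By Baire's theorem, a single $s$ works for all $g$ in a subset $\Xi\subseteq O$ such that $b(\Xi)$ is dense in some ball of $k^c$. For $g\in\Xi$, lift $|f|^s\mu_g$ to $G(k)$ by means of a Haar measure of $H(k)$. The lift is a positive eigenmeasure for $P(k)$ on the left and for $H(k)$ on the right. Hence it defines
\[
\ell_g\in\Hom_{H(k)}(\pi,\chi).
\]
Here $\pi$ is induced from a positive character of $P(k)$ which does not depend on $g$, and $\chi$ is a power of the modulus character of $H(k)$. The form $\ell_g$ is integration against a positive measure which is carried by the orbit $P(k)gH(k)$ and has full support in it. On this orbit $b$ is constant.

\begin{proof}[Proof of Theorem \ref{main}\,ii)]
For $g\in O$ and large $n$, the set $b(P(k)gK_n)$ lies within distance $q^{-n+C}$ of $b(g)$. Choose at least $\varepsilon q^{nc}$ elements $g\in\Xi$ whose images under $b$ have mutual distances greater than $q^{-n+C}$. Let $w_g\in\pi^{K_n}$ be a nonnegative function with support $P(k)gK_n$. Then $\ell_g(w_{g'})$ is positive for $g=g'$ and zero otherwise.
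\end{proof}

\section{The real case}\label{s:real}

Let $k=\RR$ and let $K\subseteq G(\RR)$ be a maximal compact subgroup. Let $\pi$ be a smooth admissible Fr\'echet representation of finite length, with Harish-Chandra module $V$. Let $V_N$ be the sum of the $K$-types whose highest weights have norm at most $N$. We define $m_N(\pi,\chi)$ as before, by restricting continuous linear forms to $V_N$. So $N$ takes the place of $q^n$.

The upper bound is much easier here. Its proof extends the degeneration argument of \cite{KS}.

\begin{theorem}
Let $c=c_\RR(G/H)$. Then $m_N(\pi,\chi)=O(N^c)$. For some principal series $\pi$ and some positive $\chi$ we have $m_N(\pi,\chi)\ge\varepsilon N^c$. One can take $\chi=1$ if $H$ is reductive or has no nontrivial real characters.
\end{theorem}

\begin{proof}
For the upper bound we may again assume $\chi=1$. Choose $A$ with $\mathfrak a\perp\mathfrak k$, and let $\bar{\mathfrak n}$ be the nilradical opposite to that of $P$. Filter $V$ by $F_N=U_N(\g)F_0$, where $F_0$ is a finite dimensional $K$-stable generating subspace. The $S(\g)$-module $\gr V$ is supported on nilpotent elements of $\mathfrak k^\perp$.

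We have $V_N\subseteq F_{CN}$ (compare \cite{Vo}). Indeed, the highest weight vectors of $\gr V$ form a finite module over those of $S(\g)/\operatorname{Ann}\gr V$. The latter form a finitely generated algebra in which the invariants of positive degree are nilpotent. A monomial in the generators whose degree is much larger than the norm of its weight is divisible by a high power of a monomial of weight zero, so it vanishes.

The space $\mathfrak k^\perp\cap\bar{\mathfrak n}^\perp\cong\mathfrak a_{\mathbb C}$ contains no nonzero nilpotent element. Hence $\gr V$ is finitely generated over $S(\bar{\mathfrak n})$. Choose $g\in G(\RR)^\circ$ such that $\mathfrak p+\Ad(g)\h$ has codimension $c$. Let $\h_\infty$ be the limit of $\Ad(g)\h$ under a one-parameter subgroup of $A$ which expands $\bar{\mathfrak n}$. Then $\h_\infty\cap\bar{\mathfrak n}$ has codimension $c$ in $\bar{\mathfrak n}$. It follows that
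\[
d_N:=\dim F_N/\h_\infty F_{N-1}=O(N^c).
\]
By semicontinuity, $\dim F_N/(\Ad(g)\h)F_{N-1}\le d_N$ for all $g$ in a nonempty open subset of $G(\RR)^\circ$. Take invariant forms $\ell_i$ and vectors $w_j\in F_N$. For these $g$, the matrix $(\ell_i(g^{-1}w_j))$ has rank at most $d_N$. Its entries are analytic in $g$, being finite under $K$ and under the center of $U(\g)$. So the same bound holds at $g=1$, which proves the upper bound.

For the lower bound take $\pi$ and $\ell_g$ from Section \ref{s:low}. For a polynomial $F$ in $c$ variables of degree at most $N$, let $w_F\in\pi$ be the function whose restriction to $K$ is $f^{2N}F(b)$. This restriction is left invariant under $K\cap P(\RR)$. It is a polynomial of degree $2N$ in the $K$-finite functions $f$ and $fb_l$, so $w_F\in V_{CN}$. For $g\in\Xi$ we have $\ell_g(w_F)=F(b(g))\,\ell_g(w_1)$ and $\ell_g(w_1)>0$. As $b(\Xi)$ is Zariski dense, $m_{CN}(\pi,\chi)\ge\binom{N+c}c$.
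\end{proof}

\end{document}
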